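\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\PGL{{\rm PGL}}
\def\Tr{{\rm Tr}}

\begin{document}

\title[Ramanujan bounds for $\GL_8$]{Endoscopy for $E_7$ and Ramanujan bounds for $\GL_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{\bf Introduction}

In this paper we use the endoscopy of the exceptional group $E_7$ to prove a new bound towards the Ramanujan conjecture for $\GL_8$, over an arbitrary number field $k$.

Let $\pi$ be a cuspidal representation of $\GL_n$ over $k$ with unitary central character $\omega_\pi$. At a place $v$, write the L-parameter of $\pi_v$ as $\bigoplus_j \phi_j\,|\cdot|^{b_j}$, with $\phi_j$ tempered and $b_j\in\R$. Listing each $b_j$ with multiplicity $\dim\phi_j$, one obtains the {\it exponents} $a_1\geq\dots\geq a_n$ of $\pi_v$. The Ramanujan conjecture predicts that they all vanish. Because $\pi_v$ is unitary and generic, one knows that
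\begin{equation}\label{E:JS}
a_{n+1-i}=-a_i\qquad\text{and}\qquad a_1<\tfrac12 .
\end{equation}
We are concerned with the sum of the positive exponents,
\[ m(\pi_v)=\sum_{a_i>0}a_i . \]
If $\pi_v$ is unramified and $q_v$ is the size of the residue field, then $q_v^{m(\pi_v)}$ is the spectral radius of the Satake parameter $c(\pi_v)$ on the exterior algebra of $\C^n$.

Shahidi \cite[Lemma 5.8]{Sh} showed that the unramified Euler factors of a Langlands-Shahidi L-function have no poles in ${\rm Re}(s)\geq1$. For $n\leq7$, all exterior powers of $\GL_n$ are of Langlands-Shahidi type, so that $m(\pi_v)<1$. The first exterior power beyond the reach of that method is the $70$-dimensional representation $\wedge^4$ of $\GL_8$. For $n=8$, the bound of Luo-Rudnick-Sarnak \cite{LRS} gives $m(\pi_v)\leq 2-\frac4{65}$, and Shahidi's result for $\wedge^3$ gives
\[ m(\pi_v)<\tfrac43 . \]
The latter is the best bound that we know of in the literature. Our main result replaces $\frac43$ by $1$, under a condition at one place.

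\begin{thm}\label{T:main}
Let $\pi$ be a cuspidal representation of $\GL_8$ over a number field $k$, with unitary central character. Suppose that there is a finite place $v_0$ at which $\pi_{v_0}$ is square-integrable modulo the center and $\omega_{\pi,v_0}(-1)=1$. Then
\[ a_1+a_2+a_3+a_4\leq1 \]
at every Archimedean place, and at every finite place where the L-parameter of $\pi_v$ has trivial monodromy. In particular, the inequality holds wherever $\pi_v$ is unramified.
\end{thm}

The sign condition holds if $\omega_\pi$ is trivial. It also holds for every square-integrable $\pi_{v_0}$ which is not supercuspidal, since the central character is then a square. The following is an immediate consequence of the theorem.

\begin{cor}
Let $\pi$ be as above and let $\pi_v$ be unramified. Then $L(s,\pi_v,\wedge^4)$ is holomorphic in ${\rm Re}(s)>1$, and
\[ |\Tr\,\wedge^4c(\pi_v)|\leq 70\,q_v,\qquad a_4\leq\tfrac14 . \]
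\end{cor}

The proof uses no analytic property of the global $\wedge^4$ L-function. It rests on the decomposition
\begin{equation}\label{E:e7}
\mathfrak e_7=\mathfrak{sl}_8\oplus\wedge^4\C^8 ,
\end{equation}
which makes $\SL_8/\mu_2$ an elliptic endoscopic group of the split simply-connected group $G$ of type $E_7$. We first establish the corresponding lifting.

\begin{thm}\label{T:lift}
Let $k$ be totally complex and let $\pi$ be a cuspidal representation of $\GL_8$ with $\omega_\pi=\mu^2$ for a unitary Hecke character $\mu$. If $\pi$ is square-integrable modulo the center at some finite place, then the pair $(\pi,\mu)$ has a weak lifting to a unitary automorphic representation of $G$.
\end{thm}

A more precise statement is Theorem \ref{T:lift2}. By (\ref{E:e7}), the weights of $\wedge^4$ are coroots of $G$. If $a_1+\dots+a_4>1$ and $\mu$ is suitably chosen, the local component of the lifting is separated from the tempered spectrum by exactly one wall of reducibility. Such a representation cannot be unitary, and this proves Theorem \ref{T:main}.

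Let us indicate where the ingredients come from. Exceptional groups were used for Ramanujan bounds by Shahidi \cite{Sh} and Kim-Shahidi \cite{KS2}, through their Levi subgroups. We isolate one endoscopic group by a cuspidal test function at $v_0$, in the way Gan \cite{G} does for the adjoint lifting of $\GL_3$; functions of this kind also underlie the work of Labesse \cite{L}. The change of signature across a wall is a basic tool in the study of unitary duals, as in Barbasch-Ciubotaru \cite{BC} and Ciubotaru \cite{C}. Finally, we need the full stable trace formula of Arthur \cite{A1}. It depends on the weighted fundamental lemma, due to Chaudouard-Laumon \cite{CL} in the split case and proved in general in the recent preprint of Halleck-Dub\'e \cite{HD}.

Three limitations should be stated. We have not been able to remove the hypothesis at $v_0$. We do not treat finite places with nontrivial monodromy. And we obtain no new bound for the largest exponent $a_1$ by itself.

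The endoscopic group is described in \S\ref{S:groups}, and the local and global facts we need about it are given in \S\ref{S:local} and \S\ref{S:spectrum}. The lifting is proved in \S\ref{S:lift}, the non-unitarity statement in \S\ref{S:nonunitary}, and Theorem \ref{T:main} in \S\ref{S:bounds}.

\section{\bf Endoscopic Groups of $E_7$}\label{S:groups}

In this section, $F$ is a local field of characteristic $0$ or a number field. All split groups are given their Chevalley models.

\subsection{\bf The group $H$}
The dual group $G^\vee$ is the adjoint group of type $E_7$. It contains an element $s$ of order $2$ whose eigenspaces on $\mathfrak e_7$ are the two summands of (\ref{E:e7}), and whose connected centralizer is $\SL_8(\C)/\mu_4$. This is the dual group of
\[ H=\SL_8/\mu_2 . \]
With $s$ and the inclusion $\xi:H^\vee\rightarrow G^\vee$, the split group $H$ is an elliptic endoscopic datum of $G$.

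To relate $H$ to $\GL_8$, set
\[ H^+=(\GL_8\times\Gm)/\{(z,z^2):z\in\Gm\}. \]
Then $H$ is the derived group of $H^+$, and is the kernel of $(g,t)\mapsto\det(g)\,t^{-4}$. The center $Z^+$ of $H^+$ is the image of $1\times\Gm$. By Hilbert's Theorem 90, the irreducible representations of $H^+$, local or automorphic, are the $\pi\boxtimes\mu^{-1}$ with $\omega_\pi=\mu^2$.

\subsection{\bf The other endoscopic data}\label{SS:others}
Let $G'$ be any endoscopic datum of $G$, with semisimple element $s'$. The component group of the centralizer of $s'$ embeds in $\pi_1(G^\vee)$, which has order $2$. The Weil group $W_F$ acts on $G'^\vee$ through this component group. Hence there are two possibilities: either $G'$ is split, and its L-group is the subgroup $G'^\vee\times W_F$ of ${}^LG$, or $G'$ is non-split and splits over a quadratic extension of $F$. A split datum is determined by the conjugacy class of $s'$.

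\subsection{\bf Coroots}\label{SS:coroots}
We identify the diagonal torus $T$ of $H$ with a maximal torus of $G$, by means of $\xi$. According to (\ref{E:e7}), the coroots of $G$ are the $56$ coroots of $H$ together with the $70$ cocharacters
\[ \alpha_I:x\mapsto(d_I(x),x),\qquad I\subset\{1,\dots,8\},\quad |I|=4 . \]
Here $d_I(x)$ is the diagonal matrix with $x$ at the positions in $I$ and $1$ elsewhere.

Let $F$ be local, and let $\chi_1,\dots,\chi_8,\mu$ be characters of $F^\times$ with $\prod_i\chi_i=\mu^2$. Restricting $\chi_1\boxtimes\dots\boxtimes\chi_8\boxtimes\mu^{-1}$ gives a character $\chi$ of $T(F)$. Its composites with the coroots of $G$ are
\begin{equation}\label{E:coroots}
\chi_i/\chi_j\quad(i\neq j)\qquad\text{and}\qquad \chi\circ\alpha_I=\mu^{-1}\prod_{i\in I}\chi_i .
\end{equation}
We write $I_H(\chi)$ and $I_G(\chi)$ for the normalized principal series. The {\it exponent} of a character $\eta$ of $F^\times$ is the real number $e$ with $|\eta|=|\cdot|^e$, where $|z|=z\bar z$ if $F=\C$.

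\begin{lemma}\label{L:two}
Suppose that the exponents $a_1\geq\dots\geq a_8$ of $\chi_1,\dots,\chi_8$ satisfy (\ref{E:JS}). Then all the characters in (\ref{E:coroots}) have exponent $<1$, with the possible exception of those for $I=\{1,2,3,4\}$ and $I=\{1,2,3,5\}$. These two have exponents $a_1+a_2+a_3+a_4$ and $a_1+a_2+a_3-a_4$.
\end{lemma}

\begin{proof}
The character $\mu$ is unitary, and $a_i-a_j<1$. Any other set $I=\{i_1<i_2<i_3<i_4\}$ has $i_4\geq6$ or $i_3\geq4$. Its exponent is then at most $a_1+a_2+a_3+a_6$ or $a_1+a_2+a_4+a_5$ respectively. Both are equal to $a_1+a_2<1$.
\end{proof}

\section{\bf Local Endoscopic Transfer}\label{S:local}

Until \S\ref{SS:PS}, $F$ is a $p$-adic field with ring of integers $\cO$ and maximal ideal $\mathfrak p$. We shall construct test functions on $G(F)$ whose transfers to $H$ have nonnegative traces on the representations that concern us.

\subsection{\bf Compatible families}
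Orbital integrals are normalized by the square root of the Weyl discriminant, and $\mathcal{SI}(G')$ is the space of stable orbital integrals on $G'(F)$. For a split datum, the transfer factor is constant on the split torus $T(F)$, and we take this constant to be $1$. The transfer of $f\in C_c^\infty(G(F))$ is written $f^{G'}$. A non-elliptic datum is a Levi subgroup of an elliptic one, and the transfer to it is the corresponding constant term.

The image of the transfer is known; see \cite{A2} and \cite[Prop. I.4.11]{MW2}.

\begin{prop}\label{P:family}
Let $f'\in\mathcal{SI}(G')$ be given for each elliptic endoscopic datum $G'$ of $G$ over $F$. Assume that
\begin{itemize}
\item[(a)] each $f'$ is invariant under the automorphisms of the datum $G'$;
\item[(b)] whenever Levi subgroups $M_1'\subset G_1'$ and $M_2'\subset G_2'$ are identified with the same endoscopic datum of a Levi subgroup of $G$, the constant terms of $f_1'$ and $f_2'$ on them agree.
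\end{itemize}
Then there is $f\in C_c^\infty(G(F))$ such that $f^{G'}=f'$ for all $G'$.
\end{prop}

In (a) and (b), an isomorphism of data acts on functions by an isomorphism of groups, followed by multiplication by a scalar multiple of a character. The multiplier is fixed by requiring the transfer factors to correspond. For split data it is equal to $1$. Indeed it is $1$ on $T(F)$, by our normalization, and a split group is generated by $T(F)$ and its root subgroups.

\subsection{\bf Congruence subgroups}
For a split group $M$ with Borel subgroup $B_M$, and for $n\geq1$, let $e_{M,n}$ be the idempotent attached to the kernel of $M(\cO)\rightarrow M(\cO/\mathfrak p^n)$. Put
\[ h_{M,n}=|(B_M\backslash M)(\cO/\mathfrak p^n)|^{-1}\cdot e_{M,n}. \]
The trace of $h_{M,n}$ on an irreducible representation is nonnegative, and is positive once $n$ is large enough. The transfer of such functions was determined by Ferrari \cite{F} for large $p$. The following weaker statement, valid for all $p$, is enough for us.

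\begin{lemma}\label{L:cong}
For each $n\geq1$, there is $f\in C_c^\infty(G(F))$ such that $f^H=h_{H,n}$ and $f^{G'}=0$ for every non-split endoscopic datum $G'$.
\end{lemma}

\begin{proof}
For elliptic $G'$, let $f'=h_{G',n}$ if $G'$ is split and $f'=0$ if not. Let $P=MN$ be a standard parabolic subgroup of a split $G'$. The constant term of $e_{G',n}$ along $P$ is $|(P\backslash G')(\cO/\mathfrak p^n)|\cdot e_{M,n}$. Hence the constant term of $h_{G',n}$ is $h_{M,n}$.

An isomorphism $M_1\simeq M_2$ of split groups respects the Chevalley models up to conjugation by the adjoint group. It therefore matches the stable orbital integrals of $h_{M_1,n}$ and $h_{M_2,n}$. Lastly, a Levi subgroup of a non-split $G'$ is non-split, so it is never identified with a Levi subgroup of a split datum. Thus Proposition \ref{P:family} applies. A non-split datum which is not elliptic is a Levi subgroup of a non-split elliptic one, so the transfer to it vanishes as well.
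\end{proof}

\subsection{\bf Pseudo-coefficients}
Let $\delta$ be a discrete series representation of $H(F)$, and let $\Sigma$ be its finite orbit under ${\rm Aut}(H)(F)$. Let $h_\delta$ be the sum of pseudo-coefficients of the members of $\Sigma$. By \cite{Kz}, its regular orbital integrals vanish off the elliptic set, and on that set they are given by the complex conjugate of the character of $\bigoplus_{\delta'\in\Sigma}\delta'$. They are thus invariant under ${\rm Aut}(H)(F)$.

\begin{lemma}\label{L:pseudo}
(i) There is $f\in C_c^\infty(G(F))$ such that $f^H=h_\delta$ and $f^{G'}=0$ for every endoscopic datum $G'$ not isomorphic to $H$.

\noindent(ii) The transfer of $h_\delta$ to any endoscopic group of $H$, other than $H$ itself, is zero.

\noindent(iii) If $\sigma$ is a constituent of a representation induced from an irreducible unitary representation of a proper Levi subgroup of $H$, then $\Tr\,\sigma(h_\delta)=0$.

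\noindent(iv) If $\sigma$ is a constituent of the restriction of an irreducible generic representation of $H^+(F)$, then $\Tr\,\sigma(h_\delta)$ is $1$ if $\sigma\in\Sigma$ and is $0$ otherwise.
\end{lemma}

\begin{proof}
(i) The stable orbital integral of $h_\delta$ is invariant under automorphisms, and all its proper constant terms vanish. So we may apply Proposition \ref{P:family}, with $f'=0$ for all the other elliptic data.

(ii) The maximal tori of $\GL_8$ have trivial $H^1$. Hence two strongly regular elements of $H(F)$ are stably conjugate exactly when they are conjugate under $\PGL_8(F)$. The orbital integrals of $h_\delta$ are therefore constant on stable classes and supported on the elliptic set. So all its $\kappa$-orbital integrals with $\kappa\neq1$ vanish, as do its constant terms.

(iii) and (iv). Let $\sigma^+$ be an irreducible representation of $H^+(F)$ which is induced from a proper parabolic subgroup. The constituents of $\sigma^+|_{H(F)}$ are conjugate under $H^+(F)$, so $h_\delta$ has the same trace on all of them. The sum of these traces is $0$, because $\sigma^+|_{H(F)}$ is properly induced. Hence each of them is $0$.

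In (iii), the inducing representation occurs in the restriction of an irreducible unitary representation of the corresponding Levi subgroup of $H^+$. The representation induced from the latter is irreducible by Bernstein's theorem \cite{Be}, and the above applies. In (iv), an irreducible generic representation of $\GL_8(F)$ is either properly induced or essentially square-integrable. In the first case the above applies again. In the second, $\sigma$ is a discrete series representation, and we use the defining property of pseudo-coefficients.
\end{proof}

\subsection{\bf Transfer of principal series}\label{SS:PS}
Let $F$ be $p$-adic and let $f$ lie in the spherical Hecke algebra of $G(F)$, with Satake transform $\hat f$. The fundamental lemma asserts that $f^H$ is represented by the spherical function with Satake transform $\hat f\circ\xi$. It holds in every residue characteristic \cite{H,N}. Moreover, $f^{G'}=0$ if $G'$ is ramified \cite[Prop. 7.5]{Ko}.

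If $F=\C$, every maximal torus is conjugate to $T$ and the transfer factor is $1$. The formula for the character of a principal series then gives
\begin{equation}\label{E:complex}
\Tr\, I_H(\chi)(f^H)=\Tr\, I_G(\chi)(f)
\end{equation}
for all test functions $f$ and all characters $\chi$ of $T(\C)$.

\section{\bf Discrete Spectrum of $H$}\label{S:spectrum}

In this section and the next, $k$ is a totally complex number field with ring of ad\`eles $\A$. The following comparison of $H$ with $H^+$ is standard; see \cite[Chap. 4]{HS} and \cite[\S5]{X}.

\begin{prop}\label{P:restrict}
(i) Let $\sigma$ be an irreducible summand of the discrete spectrum of $H$. There is a unitary discrete automorphic representation $\pi\boxtimes\mu^{-1}$ of $H^+$ such that $\sigma_u$ occurs in the restriction of $\pi_u\boxtimes\mu_u^{-1}$ at every place $u$.

\noindent(ii) Let $\pi\boxtimes\mu^{-1}$ be a unitary cuspidal representation of $H^+$, unramified at a finite set $V$ of finite places. There is a cuspidal representation $\sigma$ of $H$ such that $\sigma_u$ occurs in the restriction of $\pi_u\boxtimes\mu_u^{-1}$ for all $u$, and $\sigma_u$ is $H(\cO_u)$-spherical for $u\in V$.
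\end{prop}

\begin{proof}
(i) Extend the central character of $\sigma$ to a unitary character $\zeta$ of $Z^+(k)\backslash Z^+(\A)$. The group $H^\sharp=H^+(k)Z^+(\A)H(\A)$ is closed and normal in $H^+(\A)$, with compact quotient $\A^\times/k^\times\A^{\times4}$. An element of $k^\times$ which is everywhere locally a fourth power is a fourth power. Hence $H^+(k)Z^+(\A)\cap H(\A)=H(k)Z_H(\A)$, and
\[ L^2(H^+(k)\backslash H^+(\A),\zeta)={\rm Ind}_{H^\sharp}^{H^+(\A)}\,L^2(H(k)\backslash H(\A),\zeta). \]
The group $H^\sharp$ contains $H^+(k_\infty)$, and its product with any open compact subgroup of the finite ad\`elic points has finite index. So, at each level, the subspace induced from the discrete spectrum of $H$ is a finite sum of spaces of fixed vectors in that spectrum. It therefore decomposes discretely, and (i) follows.

(ii) Choose a character of $k\backslash\A$ with conductor $\cO_u$ at each $u\in V$. There is a cusp form in $\pi\boxtimes\mu^{-1}$, spherical at $V$, whose Whittaker function is nonzero at $1$. Its restriction to $H(\A)$ is a nonzero cusp form. We take for $\sigma$ any irreducible cuspidal representation to which this form has a nonzero projection.
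\end{proof}

\begin{cor}\label{C:residual}
Let $\sigma$ be an irreducible summand of the discrete spectrum of $H$. Suppose that, at some place $u$ where $\sigma_u$ is unramified, $\xi(c(\sigma_u))$ has at most two eigenvalues of absolute value $\geq q_u$ on $\mathfrak e_7$, counted with multiplicity. Then the representation $\pi$ in Proposition \ref{P:restrict}(i) is cuspidal.
\end{cor}

\begin{proof}
If not, then by \cite{MW1}, $\pi$ is the Speh representation attached to a cuspidal representation of $\GL_{8/d}$, for some $d\geq2$. Then $q_u$ is an eigenvalue of $c(\sigma_u)$ on $\mathfrak{sl}_8$, with multiplicity at least $\frac8d(d-1)\geq4$.
\end{proof}

\section{\bf Lifting from $\GL_8$ to $E_7$}\label{S:lift}

\subsection{\bf Stable trace formula}
Let $M$ be $G$ or $H$, and let $\lambda$ be an infinitesimal character of $M(k_\infty)$. The $\lambda$-part $I^M_{disc,\lambda}$ of the discrete part of the trace formula is the sum of
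\begin{itemize}
\item the trace on the $\lambda$-part of the discrete spectrum of $M$, and
\item a linear combination of characters of constituents of representations unitarily induced from the discrete spectra of proper Levi subgroups.
\end{itemize}
All the representations which occur are unitary and automorphic. Only finitely many of them have vectors fixed by a given open compact subgroup.

The stabilization (\cite{A1}; see \cite[\S X.5 and Thm. X.8.1]{MW2} for the form with $\lambda$ fixed) is the identity
\begin{equation}\label{E:STF}
I^M_{disc,\lambda}(f)=\sum_{M'}\iota(M,M')\sum_{\lambda'\mapsto\lambda}S^{M'}_{disc,\lambda'}(f^{M'}).
\end{equation}
Here $M'$ runs over the elliptic endoscopic data of $M$, the distributions $S^{M'}_{disc,\lambda'}$ are stable, the constants $\iota(M,M')$ are positive, and $\iota(M,M)=1$. Since $k$ is totally complex, no inner forms intervene. For the datum $H$ of $G$, the product of our local transfer factors is $1$ on regular elements of $T(k)$, so it is the canonical global transfer factor.

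\subsection{\bf The lifting}
Let $\pi$ and $\mu$ be as in Theorem \ref{T:lift}. Suppose that $u$ is a complex place, or a finite place where $\pi_u$ and $\mu_u$ are unramified. Then $\pi_u$ is an irreducible principal series, and \S\ref{SS:coroots} attaches to $(\pi_u,\mu_u)$ a character $\chi_u$ of $T(k_u)$.

\begin{thm}\label{T:lift2}
Let $V$ be a finite set of finite places at which $\pi$ and $\mu$ are unramified. There is an irreducible unitary automorphic representation $\Pi$ of $G(\A)$ such that
\begin{itemize}
\item[(i)] for all $u\in V$ and almost all other finite $u$, $\Pi_u$ is the spherical constituent of $I_G(\chi_u)$;
\item[(ii)] for every Archimedean $u$, $\Pi_u$ is a constituent of $I_G(\chi_u)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $v_0$ be a finite place where $\pi$ is square-integrable modulo the center, and let $\sigma$ be given by Proposition \ref{P:restrict}(ii). Then $\delta=\sigma_{v_0}$ is a discrete series representation. Choose a finite set $S$ of finite places, disjoint from $V$, such that
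\begin{itemize}
\item $v_0\in S$, and $\pi$, $\mu$ and $\sigma$ are unramified at all finite places outside $S$;
\item the primes in $S$ generate the class group of $k$.
\end{itemize}
Let $c=\{\xi(c(\sigma_u))\}_{u\notin S}$ be the resulting family of Satake parameters for $G$, and let $\lambda$ be the infinitesimal character of $I_G(\chi_\infty)$.

We use a test function $f=f_\infty\otimes f_S\otimes f^S$ of the following kind.
\begin{itemize}
\item At $v_0$, we take the function of Lemma \ref{L:pseudo}(i), with transfer $h_{v_0}=h_\delta$.
\item At the other $u\in S$, we take the function of Lemma \ref{L:cong}, with transfer $h_u=h_{H,n}$. Here $n$ is so large that $\Tr\,\sigma_u(h_u)>0$.
\item The function $f^S$ is spherical at all finite places outside $S$.
\item The function $f_\infty$ is any $K_\infty$-finite test function.
\end{itemize}
Write $h=h_\infty\otimes h_S\otimes h^S$ for the resulting transfer to $H(\A)$.

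We claim that only $H$ contributes to (\ref{E:STF}) for $M=G$. Suppose that $f^{G'}\neq0$. The splitting field of $G'$ has degree at most $2$, by \S\ref{SS:others}. It is unramified outside $S$ by \S\ref{SS:PS}, and it is split at every place of $S$ by Lemmas \ref{L:cong} and \ref{L:pseudo}(i). As $S$ generates the class group, this field is $k$. So $G'$ is split. Being isomorphic to $H$ at $v_0$, it is isomorphic to $H$ over $k$.

Next, by Lemma \ref{L:pseudo}(ii), only the principal term contributes to (\ref{E:STF}) for $M=H$ and the function $h$. By Lemma \ref{L:pseudo}(iii), the terms of $I^H_{disc,\lambda'}(h)$ coming from proper Levi subgroups vanish. We obtain
\begin{equation}\label{E:simple}
I^G_{disc,\lambda}(f)=\iota(G,H)\sum_{\sigma'}m_{\sigma'}\,\Tr\,\sigma'(h).
\end{equation}
The sum is over the discrete automorphic representations $\sigma'$ of $H$ whose infinitesimal character maps to $\lambda$, and $m_{\sigma'}$ is the multiplicity of $\sigma'$.

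Since $f_S$ and $h_S$ are fixed, only finitely many representations can contribute to either side as $f_\infty$ and $f^S$ vary. We may thus choose $f^S$ so that its Satake transform is $1$ at $c$ and is $0$ at every other family of Satake parameters which occurs. Only the $\sigma'$ whose Satake parameters map to $c$ then remain on the right.

By Lemma \ref{L:two} and Corollary \ref{C:residual}, each remaining $\sigma'$ comes from a cuspidal representation of $H^+$, whose local components are generic. This has two consequences. First, $\Tr\,\sigma'_S(h_S)\geq0$, by Lemma \ref{L:pseudo}(iv) and the choice of the other $h_u$. Second, $\sigma'_\infty$ is a full principal series $I_H(\chi_{\sigma'})$. By (\ref{E:complex}), the right side of (\ref{E:simple}) is therefore a finite sum
\[ \sum_{\sigma'}b_{\sigma'}\,\Tr\, I_G(\chi_{\sigma'})(f_\infty),\qquad\text{with }b_{\sigma'}\geq0\text{ and }b_\sigma>0 . \]
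When this is expanded in irreducible characters, any constituent $J$ of $I_G(\chi_\infty)$ has a positive coefficient. By the linear independence of characters of $G(k_\infty)$, some representation $\Pi$ contributing to the left side has $\Pi_\infty\simeq J$. This $\Pi$ is unitary and automorphic, and is spherical outside $S$ with Satake parameters $c$.
\end{proof}

\section{\bf Non-Unitary Principal Series}\label{S:nonunitary}

In this section, $F$ is $\C$ or a $p$-adic field. In the $p$-adic case, all characters are assumed to be unramified. For real spherical parameters, the following result is contained in the classification of \cite{BC,C}. We give a direct proof in the generality we need.

\begin{prop}\label{P:nonunitary}
Let $\chi_1,\dots,\chi_8,\mu$ and $\chi$ be as in Lemma \ref{L:two}. Assume that
\begin{itemize}
\item[(a)] $\chi_{9-i}=\overline{\chi_i}^{\,-1}$ for all $i$;
\item[(b)] $\chi_1\chi_2\chi_3\chi_4=\mu\cdot|\cdot|^b$, where $b=a_1+a_2+a_3+a_4$;
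\item[(c)] $a_1+a_2+a_3-a_4<1<b$.
\end{itemize}
Then no constituent of $I_G(\chi)$ is unitary.
\end{prop}

\begin{proof}
For $0\leq t\leq1$, put $\chi^{(t)}=\chi\cdot|\chi|^{t-1}$, so that $\chi^{(0)}$ is unitary and $\chi^{(1)}=\chi$. Let $w$ be the element $(18)(27)(36)(45)$ of the Weyl group of $H$. By (a), $w$ inverts $|\chi|$, and $w$ is a product of reflections in coroots on which $\chi^{(0)}$ is trivial. Hence $w\chi^{(t)}=\overline{\chi^{(t)}}^{\,-1}$.

Let $\beta=\alpha_{\{1,2,3,4\}}$ and $t_0=1/b\in(0,1)$. Then $\chi^{(t)}\circ\beta=|\cdot|^{tb}$, with $0\leq tb<2$. By Lemma \ref{L:two} and (c), the exponent of $\chi^{(t)}\circ\alpha$ lies in $(-1,1)$ for every coroot $\alpha\neq\pm\beta$.

If $F$ is $p$-adic, we pass to the adjoint group $G_{ad}$. Extend $\chi$ to an unramified character of its maximal torus; the two preceding paragraphs remain valid. The image of $G(F)$ is a normal subgroup of finite index in $G_{ad}(F)$. So an irreducible representation of $G_{ad}(F)$ is unitary as soon as one constituent of its pullback to $G(F)$ is. Write $I(t)$ for the principal series attached to $\chi^{(t)}$, on $G_{ad}(F)$ if $F$ is $p$-adic and on $G(\C)$ otherwise.

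An unramified principal series of a split adjoint $p$-adic group is reducible only if the inducing character is $|\cdot|$ on some coroot \cite{Ka}. Over $\C$, a principal series is reducible only if the inducing character is $z^p\bar z^q$ on some coroot, with integers $p,q\geq1$ \cite{D}. Hence $I(t)$ is irreducible for $t\neq t_0$. It remains to show that $I(1)$ is not unitary.

Choose the Borel subgroup so that $|\chi|$ is dominant. Realize all the $I(t)$ on one space of functions on a maximal compact subgroup $K$, hyperspecial if $F$ is $p$-adic, with the $L^2$-product $(\,,\,)$. Let $A(t)$ be the intertwining operator attached to $w$, normalized to be the identity on the minimal $K$-type. In the $p$-adic case, this means the spherical line.

The operator $A(t)$ is a product of normalized rank one operators, one for each positive coroot made negative by $w$. The coroot $\beta$ is among these, since $w$ inverts $|\chi|$. All the factors are real analytic on $[0,1]$, and those with $\alpha\neq\beta$ are invertible there. The factor for $\beta$ is induced from the normalized operator $N(x)$ of $\SL_2(F)$ for the character $|\cdot|^x$, with $x=tb$. For $0\leq x<2$, the operator $N(x)$ is invertible except at $x=1$. At that point it has a nonzero kernel, and $N(x)^{-1}=N(-x)$ has a simple pole. Thus there is a $K$-isotypic subspace $U$, of finite dimension, such that
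\begin{equation}\label{E:pole}
\ker A(t_0)|_U\neq0,\quad\text{and the only singularity of $(A(t)|_U)^{-1}$ is a simple pole at $t_0$.}
\end{equation}

The form $(A(t)y,y')$ is invariant for $I(t)$. For $t\neq t_0$, it is a multiple of a Hermitian form by Schur's lemma, and so it is Hermitian by our normalization. Schur's lemma also gives $A(0)=1$. By continuity, $A(t)|_U$ is positive definite for $t<t_0$.

Suppose that $I(1)$ is unitary. Then $A(1)$ is positive definite, and hence so is $A(t)|_U$ for $t>t_0$. Take a unit vector $y\in U$ killed by $A(t_0)$. The analytic function $(A(t)y,y)$ is nonnegative and vanishes at $t_0$, so it is $O((t-t_0)^2)$. The same is then true of the smallest eigenvalue of $A(t)|_U$. This contradicts (\ref{E:pole}).
\end{proof}

\section{\bf Application to Ramanujan Bounds}\label{S:bounds}

\subsection{\bf The exterior cube}
To ensure that only one wall is crossed, we need the bound coming from the Langlands-Shahidi method.

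\begin{prop}\label{P:cube}
Let $\pi$ be a cuspidal representation of $\GL_8$ with unitary central character. If $v$ is complex, or if $v$ is finite and $\pi_v$ is unramified, then $a_1+a_2+a_3\leq1$.
\end{prop}

\begin{proof}
Let $P=MN$ be the maximal parabolic subgroup of the split group $E_8$ with $M_{der}=\SL_8$. The standard representation of $\SL_8$ extends to $M$. Let $\tau$ be a generic cuspidal constituent of the pullback of $\pi$ to $M$. The dual of $M$ acts on the Lie algebra of the dual of $N$ by $r_1\oplus r_2\oplus r_3$. Up to twists and duals, these are $\wedge^3$, $\wedge^2$ and the standard representation. The exponents of $r_1$ at $v$ are the sums $a_i+a_j+a_l$ with $i<j<l$.

For finite $v$, the factor $L(s,\tau_v,r_1)$ is holomorphic in ${\rm Re}(s)\geq1$ by \cite[Lemma 5.8]{Sh}, which gives the assertion. The extension of this result to other places is due to Kim \cite{Ki}. We recall the argument for a complex place $v$.

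Suppose that $e=a_1+a_2+a_3>1$. Twisting $\tau$ by a unitary Hecke character $\eta$, through the fundamental weight attached to $P$, twists $r_i$ by $\eta^i$. We may prescribe $\eta$ on the unit circle at $v$ and on the units at one finite place. In this way, we arrange that one of the characters of exponent $-e$ occurring in $r_1$ at $v$ is trivial on the unit circle, and that $\eta$ is highly ramified. By the latter condition, the Eisenstein series attached to $\tau$ and its intertwining operator $M(s)$ are holomorphic in ${\rm Re}(s)>0$; see \cite[\S2]{KS1}.

Let $S$ be a large finite set of places containing the Archimedean ones. The formula for the Whittaker coefficient of the Eisenstein series \cite{Sh} shows that $\prod_iL^S(1+is,\tau,r_i)$ has no zeros in ${\rm Re}(s)>0$. The standard and twisted exterior square partial L-functions are holomorphic in ${\rm Re}(s)>1$ \cite{JS1,JS2}. Hence $L^S(s,\tau,r_1)$ has no zeros in ${\rm Re}(s)>1$. All three Euler products converge absolutely in ${\rm Re}(s)>2$ \cite[Thm. 5.1]{Sh}. It follows that
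\[ R(s)=\prod_{i=1}^3\frac{L^S(is,\tau,r_i)}{L^S(1+is,\tau,r_i)} \]
has no zeros in ${\rm Re}(s)>1$.

On vectors spherical outside $S$, one has $M(s)=R(s)\bigotimes_{u\in S}M_u(s)$. The unnormalized local operators $M_u(s)$ do not vanish at any point. So $M_v(s)$ is holomorphic in ${\rm Re}(s)>1$.

On the other hand, $\tau_v$ is a principal series. For a coroot $\alpha$ belonging to $N$, write the composite of the inducing character with $\alpha$ as
\[ z\mapsto(z/\sqrt{z\bar z})^{n_\alpha}(z\bar z)^{x_\alpha(s)}. \]
On the minimal $K$-type, $M_v(s)$ acts by a nonzero constant times $\prod_\alpha(x_\alpha(s)+|n_\alpha|/2)^{-1}$ \cite{D}. By our choice of $\eta$, this has a pole on the line ${\rm Re}(s)=e$, which is a contradiction.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:main}}
Let $v$ be a place as in the theorem. We may assume $v\neq v_0$, since $\pi_{v_0}$ is tempered. By \cite[Lemma 4.1.2]{CHT}, there is a solvable Galois extension $k'/k$ such that
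\begin{itemize}
\item $k'$ is totally complex and $v_0$ splits completely in $k'$;
\item the local degree is even at each of the finitely many places $u$ with $\omega_{\pi,u}(-1)=-1$;
\item if $v$ is finite, the L-parameter of $\pi_v$ becomes unramified above $v$.
\end{itemize}
The first two conditions are compatible because $\omega_{\pi,v_0}(-1)=1$.

The base change of $\pi$ to $k'$ exists by \cite{AC}. It stays cuspidal at each cyclic step, because it keeps a square-integrable component above $v_0$. Its local parameters are the restrictions of those of $\pi$ \cite{AC,HT}, so the exponents above $v$ are unchanged. Replacing $k$ by $k'$, we may therefore assume that $k$ is totally complex, that $\omega_{\pi,u}(-1)=1$ for all $u$, and that $v$ is complex or $\pi_v$ is unramified.

An element of $k^\times$ which is everywhere locally a square is a square. So the $2$-torsion subgroup of $k^\times\backslash\A^\times$ is the image of $\prod_u\{\pm1\}$. As $\omega_\pi$ is trivial on this subgroup, we have $\omega_\pi=\mu^2$ for a unitary Hecke character $\mu$.

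Now suppose that $b=a_1+a_2+a_3+a_4>1$. By Proposition \ref{P:cube}, $a_4>0$ and
\[ a_1+a_2+a_3-a_4<1 . \]
Let $\chi_1,\dots,\chi_8$ be the inducing characters of $\pi_v$. None of their exponents is zero, and $\pi_v$ is unitary. So we may order them so that $\chi_i$ has exponent $a_i$ and $\chi_{9-i}=\overline{\chi_i}^{\,-1}$. The unitary character $\chi_1\chi_2\chi_3\chi_4|\cdot|^{-b}$ is then a square root of $\omega_{\pi,v}$. After multiplying $\mu$ by a quadratic Hecke character with the appropriate component at $v$, we have
\[ \chi_1\chi_2\chi_3\chi_4=\mu_v\cdot|\cdot|^b . \]
In particular, $\mu_v$ is unramified if $v$ is finite.

Apply Theorem \ref{T:lift2}, with $V=\{v\}$ if $v$ is finite and $V=\emptyset$ otherwise. It shows that $I_G(\chi_v)$ has a unitary constituent. This contradicts Proposition \ref{P:nonunitary}. Hence $b\leq1$. \qed

\end{document}
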